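\documentclass[10pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand\ve{\varepsilon}
\newcommand\CC{{\mathbb C}}
\newcommand\EE{{\mathbb E}}
\newcommand\HH{{\mathbb H}}
\newcommand\PP{{\mathbb P}}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cG{{\mathcal G}}
\newcommand\cH{{\mathcal H}}
\newcommand\cM{{\mathcal M}}
\newcommand\cR{{\mathcal R}}
\newcommand\cT{{\mathcal T}}
\newcommand\br{{\boldsymbol\rho}}

\begin{document}

\title[Large deviations from the fractional Fick's law]{Large deviations of the density and of the current for the boundary driven exclusion process with long jumps}
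\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Large deviation principles for the stationary density, for the trajectory of the density and for the current are proved for the exclusion process with long jumps coupled to two infinite reservoirs. They hold for every tail exponent $\gamma\in(0,2)$ and all reservoir densities in $(0,1)$. The non-equilibrium free energy equals the quasi-potential and is strictly convex. The generating function of the current is analytic and is given by a scalar variational formula.
\end{abstract}

\keywords{Exclusion process with long jumps, Fick's law, Large deviations, Quasi-potential, Stable polynomials}
\subjclass{60K35, 60F10, 82C22, 35R11}

\maketitle

\section{Introduction}

A symmetric exclusion process placed between two reservoirs of unequal densities settles into a stationary state which carries a current and has long range correlations (\cite{Spohn}). For nearest neighbor jumps this state is understood far beyond the law of large numbers. The large deviation functional of the density, or non-equilibrium free energy, was computed by Derrida, Lebowitz and Speer (\cite{DLS}). It agrees with the quasi-potential of the macroscopic fluctuation theory (\cite{BDGJL1,BDGJL2,BG,Far}). The generating function of the current was predicted by Derrida, Dou\c{c}ot and Roche (\cite{DDR}), and Bodineau and Derrida derived it from their additivity principle (\cite{BD}). Here we deal with jumps whose law has a tail $|z|^{-1-\gamma}$ with $\gamma<2$, for which no exact solution is known.

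The stationary state of this model was studied by Bernardin and Jim\'enez Oviedo (\cite{BJ}). For $\gamma\in(1,2)$ they proved a law of large numbers for the density and a fractional Fick's law for the mean current, and they set as a goal a macroscopic fluctuation theory for superdiffusive systems. The laws of large numbers have since been extended to the dynamics, to smaller $\gamma$ and to reservoirs of other strengths (\cite{BGJ,JR,BCGS,BGJS}). Static large deviations have been obtained for two other long range models: the zero-range process (\cite{BGJS}) and the Gaussian Ginzburg--Landau dynamics. For the latter, Bernardin, Gon\c{c}alves and Mangi (\cite{BGM}) also prove the dynamical principle and identify the quasi-potential, following the program of \cite{BC}. In both models the stationary state is a product measure. Independent L\'evy flights, whose Hamiltonian is exponential like ours, are discussed in \cite{BH}. For the exclusion process the stationary state is not a product measure, and we know of no result on its large deviations or on its non-equilibrium Gaussian fluctuations.

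In this paper both theorems of \cite{BJ} are strengthened to large deviation principles, for all $\gamma\in(0,2)$. We show that the non-equilibrium free energy is the quasi-potential, that it is strictly convex, and that its Legendre transform is analytic. A central limit theorem with explicit covariance follows. For the current we prove the additivity principle and the convergence of all cumulants. We also compute the limiting generating function, which differs from the diffusive one.

The proofs rest on the theory of stable polynomials of Borcea, Br\"and\'en and Liggett (\cite{BBL}), who showed that symmetric exclusion preserves stability. Creation and annihilation of particles are treated in \cite{Wag}, and stability was used for central limit theorems in \cite{Lig}. We use it to close a Hamilton--Jacobi equation for the logarithmic Laplace transform of the density. The error in the closure is small for regular test functions, and it has a sign for all test functions. The sign yields the large deviation lower bounds, with no need for a perturbed dynamics or for the approximation of paths by smooth ones. Hamilton--Jacobi equations are a classical route to large deviations (\cite{FK}). Our upper bound for paths is the usual one of \cite{KOV}, and analyticity is obtained by the argument of Yang and Lee.

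Section \ref{sec:model} contains the model and the statements. Section \ref{sec:ham} collects what we need about the restricted fractional Laplacian and the Hamiltonian. The theorems are proved in Section \ref{sec:proofs}, except for three lemmas which are left to the Appendix.

\section{Model and Results}
\label{sec:model}

Throughout the paper $\gamma\in(0,2)$ and $\alpha,\beta\in(0,1)$. Let $p$ be the probability on $\ZZ$ with $p(0)=0$ and $p(z)=c_\gamma|z|^{-1-\gamma}$ for $z\neq0$. For $N\ge2$ put $n=N-1$, $\Lambda_N=\{1,\dots,n\}$ and
$$r_x^-=\sum_{y\le0}p(y-x),\qquad r_x^+=\sum_{y\ge N}p(y-x).$$
The process of \cite{BJ} lives on $\Omega_N=\{0,1\}^{\Lambda_N}$ and has generator
\begin{equation*}
\begin{split}
(L_Nf)(\eta)&=\frac12\sum_{x,y\in\Lambda_N}p(y-x)[f(\eta^{xy})-f(\eta)]\\
&\quad+\sum_{x\in\Lambda_N}[r_x^-\,b_\alpha(\eta_x)+r_x^+\,b_\beta(\eta_x)]\,[f(\eta^x)-f(\eta)].
\end{split}
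\end{equation*}
Here $b_a(i)=i(1-a)+(1-i)a$, the configuration $\eta^{xy}$ is obtained by exchanging $\eta_x$ and $\eta_y$, and $\eta^x$ by flipping $\eta_x$. The invariant probability is denoted by $\mu_N$.

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and the norm of $L^2=L^2(0,1)$. Let $\cM$ be the set of measurable $\rho:(0,1)\to[0,1]$ with the weak topology of $L^2$. It is compact and metrizable. Its elements are always extended by $\alpha$ to the left of $(0,1)$ and by $\beta$ to the right. A \emph{step function} is a function which is constant on each cell $(\frac{x-1}n,\frac xn]$, $x\in\ZZ$. The empirical density $\pi^N\in\cM$ is the step function with values $\eta_x$, $x\in\Lambda_N$. Since $x/N$ lies in the cell of $x$, the large deviation principles below apply equally to the empirical measure of \cite{BJ}.

Let $D$ be the set of $(u,v)\in\RR^2$ with at least one coordinate in $(0,1)$. The symbol $\iint$ stands for integration over $D$ with respect to $du\,dv$. Put
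$$K(u,v)=\frac{c_\gamma}{|u-v|^{1+\gamma}},\qquad \nabla f(u,v)=f(v)-f(u),\qquad \cE(f,g)=\frac12\iint K\,\nabla f\,\nabla g,$$
and $\cE(f)=\cE(f,f)$. Let $\HH_{a,b}$ be the set of $f$ with $\cE(f)<\infty$ and \emph{exterior values} $a,b$, that is, $f=a$ on $(-\infty,0)$ and $f=b$ on $(1,\infty)$. Its bounded elements form $\HH^\infty_{a,b}$. The indices are omitted when $a=b=0$. The self-adjoint operator $A$ on $L^2$ associated with the Dirichlet form $(\cE,\HH)$ is the restricted fractional Laplacian.

Let $\psi$ be the minimizer of $\cE$ on $\HH_{0,1}$. It satisfies $0\le\psi\le1$ and $\cE(\psi,\phi)=0$ for $\phi\in\HH$. The conductance and the stationary profile are
$$\cC=\cE(\psi),\qquad \bar\rho=\alpha+(\beta-\alpha)\psi .$$
Let $\Phi(t)=e^t-1-t$ and $s\in\RR$. For $\rho\in\cM_\cE:=\cM\cap\HH_{\alpha,\beta}$ and $h\in\HH^\infty_{0,s}$ we define the Hamiltonian
\begin{equation}
\label{eq:H}
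\cH(\rho,h)=-\cE(\rho,h)+\cR(\rho,h),\qquad \cR(\rho,h)=\iint K\rho(u)(1-\rho(v))\,\Phi(\nabla h).
\end{equation}

Let $\cT$ be a time interval $[a,b]$ or $(-\infty,b]$. A path $\br=(\rho_t)_{t\in\cT}$ in $\cM$ is \emph{admissible} if it is continuous and $\int_\cT\cE(\rho_t-\bar\rho)\,dt<\infty$. Its action is
\begin{equation}
\label{eq:I}
I_\cT(\br)=\sup\ \sum_{i=1}^k\Big\{\langle\rho_{t_i}-\rho_{t_{i-1}},\phi_i\rangle-\int_{t_{i-1}}^{t_i}\cH(\rho_t,\phi_i)\,dt\Big\},
\end{equation}
where the supremum runs over $k\ge1$, times $t_0<\dots<t_k$ in $\cT$ and $\phi_i\in C_c^\infty(0,1)$. Other paths have infinite action. This is the usual form of the dynamical rate function with an energy condition (\cite{BLM}), written with test functions which are piecewise constant in time. The quasi-potential is
$$V(\rho)=\inf\{I_{(-\infty,0]}(\br)\ ;\ \rho_0=\rho\}.$$
By Lemma \ref{lem:I}, the paths of finite action in this infimum tend to $\bar\rho$ in $L^2$ as $t\to-\infty$.

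We begin with the stationary density.

\begin{thm}
\label{thm:static}
Let $\gamma\in(0,2)$ and $\alpha,\beta\in(0,1)$.
\begin{enumerate}[(i)]
\item Under $\mu_N$, the density $\pi^N$ satisfies a large deviation principle on $\cM$ with speed $N$ and rate function $V$. The function $V-\|\cdot\|^2$ is convex and $V(\rho)\ge\|\rho-\bar\rho\|^2$.
\item The functions $P_N(h)=n^{-1}\log\mu_N(e^{n\langle\pi^N,h\rangle})$ extend holomorphically to the tube $\{h\in L^\infty((0,1);\CC)\,;\,\|\mathrm{Im}\,h\|_\infty<\pi/2\}$ and converge there to a holomorphic function $P$. For real $h$, $P$ is the Legendre transform of $V$.
\item For $\phi\in L^\infty(0,1)$, the variable $\sqrt n\,\langle\pi^N-\mu_N(\pi^N),\phi\rangle$ converges in law to a centered Gaussian variable with variance
\begin{equation}
\label{eq:var}
\int_0^1\bar\rho(1-\bar\rho)\phi^2\,du-\int_0^\infty dt\iint K\,(\nabla\bar\rho)^2\,(e^{-tA}\phi)(u)\,(e^{-tA}\phi)(v),
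\end{equation}
where $e^{-tA}\phi$ is extended by $0$ outside $(0,1)$.
\end{enumerate}
\end{thm}

Part (i) contains the hydrostatic limit of \cite{BJ}, with an exponential rate.

We turn to the current. Let $Q_t$ be the net number of particles which enter the right reservoir during $[0,t]$, and let
$$\lambda_N(s)=\lim_{t\to\infty}t^{-1}\log\EE[e^{sQ_t}].$$
This is the Perron eigenvalue of the tilted generator $L_{N,s}$ written in Appendix \ref{app:gen}. As $t\to\infty$, $Q_t/t$ satisfies a large deviation principle whose rate function is the Legendre transform $\lambda_N^*$. The mean stationary current, called $\langle W_1\rangle_N$ in \cite{BJ}, is $\lambda_N'(0)$. As in \cite{DDR} we put
$$\omega=\alpha(1-\beta)(e^s-1)+\beta(1-\alpha)(e^{-s}-1)\in(-1,\infty).$$

\begin{thm}
\label{thm:current}
Let $\gamma\in(0,2)$ and $\alpha,\beta\in(0,1)$.
\begin{enumerate}[(i)]
\item The additivity principle holds: for every $s\in\RR$,
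\begin{equation}
\label{eq:add}
\lim_{N\to\infty}N^{\gamma-1}\lambda_N(s)=\lambda(s):=\sup_{\rho\in\cM_\cE}\ \inf_{h\in\HH^\infty_{0,s}}\cH(\rho,h).
\end{equation}
\item We have $\lambda(s)=F(\omega)$, where $F$ depends only on $\gamma$, is holomorphic on $\CC\setminus(-\infty,-1]$, and is given by
\begin{align}
F(\sinh^2a)&=\inf_g\ \frac12\iint K\sinh^2(\nabla g),&&a\ge0,\label{eq:F+}\\
F(-\sin^2a)&=-\inf_g\ \frac12\iint K\sin^2(\nabla g),&&0\le a<\pi/2.\label{eq:F-}
\end{align}
Both infima run over $g\in\HH_{0,a}$ with $0\le g\le a$.
\item For all $k\ge1$ and $j\in\RR$,
$$N^{\gamma-1}\lambda_N^{(k)}(0)\to\lambda^{(k)}(0),\qquad N^{\gamma-1}\lambda_N^*(N^{1-\gamma}j)\to\lambda^*(j).$$
The case $k=1$ is the fractional Fick's law $N^{\gamma-1}\langle W_1\rangle_N\to(\alpha-\beta)\,\cC$.
\end{enumerate}
\end{thm}

\begin{rem}
For diffusive exclusion the corresponding formula is $F(\sinh^2a)=\cC a^2$, and it is expected to hold on a large class of graphs (\cite{DDR,BD,ABDS}). Long jumps are outside this class. Indeed $\sinh^2t\ge t^2+t^4/3$, so (\ref{eq:F+}) is strictly larger than $\cC a^2$ for every $a>0$.
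\end{rem}

The last result concerns trajectories. From now on $\pi^N_t$ is the empirical density of the process with generator $n^\gamma L_N$.

\begin{thm}
\label{thm:dyn}
Let $\gamma\in(0,2)$, $\alpha,\beta\in(0,1)$ and $T>0$. Assume that the initial configurations are deterministic and that $\pi_0^N\to\rho_{\rm in}$ in $\cM$. Then $(\pi_t^N)_{t\le T}$ satisfies a large deviation principle in the Skorokhod space $D([0,T],\cM)$ with speed $N$. The rate function is good. It equals $I_{[0,T]}(\br)$ if $\rho_0=\rho_{\rm in}$ and $+\infty$ otherwise.
\end{thm}

\begin{rem}
We do not obtain for $V$ a static formula like that of \cite{DLS}, and we do not know whether one exists. The diffusive range $\gamma\ge2$ and reservoirs whose strength depends on $N$ are not treated here.
\end{rem}

\section{The Hamiltonian and its discretization}
\label{sec:ham}

Let $K_N(u,v)=n^{1+\gamma}p(y-x)$ when $u$ and $v$ lie in the cells of $x$ and $y$. Then $K_N\le8K$, and $K_N\to K$ off the diagonal. We define $\cE_N$, $A_N$, $\psi^N$, $\bar\rho^N$, $\cR_N$ and $\cH_N$ as in Section \ref{sec:model}, with $K_N$ in place of $K$ and with step functions only. Let $\Pi_N$ denote averaging over cells, and put $df=\sqrt K\,\nabla f$ and $d_Nf=\sqrt{K_N}\,\nabla f$.

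For $u\in(0,1)$, the integrals of $K(u,\cdot)$ and $K_N(u,\cdot)$ over each exterior half-line are at least $c_0=c_\gamma/\gamma$. Hence $e^{-tA}$ and $e^{-tA_N}$ have norm at most $e^{-c_0t}$ on $L^2$ and on $L^\infty$. The space $\HH$ consists of the elements of $H^{\gamma/2}(\RR)$ which vanish outside $(0,1)$, so it is compactly embedded in $L^2$.

\begin{lem}
\label{lem:disc}
\begin{enumerate}[(a)]
\item If $f\in\HH_{a,b}$, then $\cE_N(\Pi_Nf)\le8\,\cE(f)$ and $d_N\Pi_Nf\to df$ in $L^2(D)$.
\item Let $f_N$ be step functions with exterior values $a,b$ and $\sup_N\cE_N(f_N)<\infty$. Along a subsequence, $f_N$ converges in $L^2$ and a.e.\ to some $f\in\HH_{a,b}$, and $d_Nf_N\to df$ weakly in $L^2(D)$.
\item We have $\psi^N\to\psi$ in $L^2$ and $d_N\psi^N\to d\psi$ in $L^2(D)$. If $f_N\to f$ weakly in $L^2$, then $A_N^{-1}\Pi_Nf_N\to A^{-1}f$ in the same two senses, and $e^{-tA_N}\Pi_Nf_N\to e^{-tA}f$ in $L^2$ for $t>0$.
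\end{enumerate}
\end{lem}

\begin{proof}
The proof is in Appendix \ref{app:disc}.
\end{proof}

Our test functions are $\cD=A^{-1}L^\infty$ and $\cD_s=s\psi+\cD$. Note that $C_c^\infty(0,1)\subset\cD\subset\HH^\infty$. For $h=s\psi+\phi\in\cD_s$ and $\rho\in\cM_\cE$ we have
\begin{equation}
\label{eq:ext}
\cE(\rho,h)=s(\beta-\alpha)\,\cC+\langle\rho-\bar\rho,A\phi\rangle .
\end{equation}
We use this formula to define $\cH(\rho,h)$ for all $\rho\in\cM$. The extension is still convex in $h$. We discretize $h$ by
$$h^N=s\psi^N+A_N^{-1}\Pi_NA\phi .$$

Let $R_m=m(m+A)^{-1}$. It is a contraction of $L^\infty$ with range in $\cD$, and it is compact from $L^2$ to $\HH$. By the spectral theorem, $\cE^{(m)}(w):=\langle w,AR_mw\rangle$ is at least $\cE(R_mw)$, and it increases to $\cE(w)\in[0,\infty]$ as $m\to\infty$.

\begin{lem}
\label{lem:H}
\begin{enumerate}[(a)]
\item For $h\in\cD_s$, the function $\cH(\cdot,h)$ is continuous on $\cM$. Let $\Sigma$ be the convex hull of a finite subset of $\cD_s$. Then, uniformly in $h\in\Sigma$ and in step functions $\rho\in\cM$,
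$$K_N\Phi(\nabla h^N)\to K\Phi(\nabla h)\ \text{ in }L^1(D),\qquad \cH_N(\rho,h^N)-\cH(\rho,h)\to0.$$
\item If $h_j,h\in\HH^\infty_{0,s}$ are uniformly bounded and $\cE(h_j-h)\to0$, then $\cR(\cdot,h_j)\to\cR(\cdot,h)$ uniformly on $\cM$. Every $h\in\HH^\infty_{0,s}$ is such a limit of elements of $s\psi+C_c^\infty(0,1)$.
\item There are constants $\kappa=\kappa(s)>0$ and $C(s)$, with $C(0)=0$, such that for all $m\ge1$, $\rho\in\cM$ and $w=\rho-\bar\rho$,
$$\cH(\rho,s\psi+\kappa R_mw)\le C(s)-\tfrac\kappa2\,\cE^{(m)}(w).$$
\end{enumerate}
\end{lem}

\begin{proof}
(a) The kernel $K\Phi(\nabla h)$ is integrable, so it is a limit in $L^1(D)$ of finite sums of product functions. With (\ref{eq:ext}) this gives the continuity.

Let now $h$ depend on $N$ and converge in $\Sigma$. The map $h\mapsto h^N$ is affine, so by Lemma \ref{lem:disc}(c) the functions $|d_Nh^N|^2$ converge in $L^1(D)$. The ratios $\Phi(\nabla h^N)/(\nabla h^N)^2$ are uniformly bounded and converge locally in measure. This proves the first limit. The second follows from it, from (\ref{eq:ext}) and from the discrete version of (\ref{eq:ext}).

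(b) On bounded sets $|\Phi(t)-\Phi(t')|\le C(|t|+|t'|)|t-t'|$, and the Cauchy--Schwarz inequality gives the first claim. For the second, contract $h-s\psi$ slightly towards the point $1/2$ and mollify it.

(c) For $\kappa\le1$ the function $h=s\psi+\kappa R_mw$ satisfies $|\nabla h|\le|s|+2$. With $B=e^{|s|+2}$ we get
$$\cR(\rho,h)\le B\,\cE(h)\le Bs^2\cC+B\kappa^2\cE^{(m)}(w).$$
Take $\kappa=1/(2B)$ and use (\ref{eq:ext}).
\end{proof}

The action is nonnegative, and it is superadditive in the time interval.

\begin{lem}
\label{lem:I}
For every continuous path, admissible or not, $I_\cT$ equals the supremum in (\ref{eq:I}) taken over $\phi_i\in\cD$. For admissible paths one may also take $\phi_i\in\HH^\infty$. The level sets of $I_\cT$ are compact for locally uniform convergence. Finally, if $I_\cT(\br)<\infty$, then as $t\downarrow\inf\cT$ the profile $\rho_t$ converges in $L^2$, to $\rho_a$ if $\cT=[a,b]$ and to $\bar\rho$ if $\cT=(-\infty,b]$.
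\end{lem}

\begin{proof}
Let $\tilde I_\cT$ be the supremum over $\phi_i\in\cD$. By Lemma \ref{lem:H}(b), on admissible paths the classes $C_c^\infty$, $\cD$ and $\HH^\infty$ give the same supremum. Put $w_t=\rho_t-\bar\rho$ and $\kappa=\kappa(0)$. We claim that for every continuous path
\begin{equation}
\label{eq:energy}
\|w_b\|^2-\|w_a\|^2+\int_a^b\cE(w_t)\,dt\le\frac2\kappa\,\tilde I_{[a,b]}(\br).
\end{equation}
Take a partition of $[a,b]$ and $\phi_i=\kappa R_mw_{t_i}$. Since $R_m\ge0$ as an operator,
$$\sum_i\langle w_{t_i}-w_{t_{i-1}},\phi_i\rangle\ge\frac\kappa2\big(\langle w_b,R_mw_b\rangle-\langle w_a,R_mw_a\rangle\big).$$
Let the mesh tend to $0$. For $t\in(t_{i-1},t_i]$ we have $w_{t_i}\to w_t$ weakly. Since $AR_m$ is bounded and $R_m:L^2\to\HH$ is compact, $\cH(\rho_t,\phi_i)$ converges boundedly to $\cH(\rho_t,\kappa R_mw_t)$. Applying Lemma \ref{lem:H}(c) and letting $m\to\infty$ gives (\ref{eq:energy}).

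By (\ref{eq:energy}), a continuous path with $\tilde I_\cT<\infty$ is admissible. Hence $\tilde I_\cT=I_\cT$. In particular $I_\cT$ is a supremum of continuous functionals, and its level sets are closed. They are also equicontinuous, because for $\phi\in\cD$ and $\xi\in\RR$
$$\xi\langle\rho_{t'}-\rho_t,\phi\rangle\le I_\cT(\br)+(t'-t)\max_\cM|\cH(\cdot,\xi\phi)|,\qquad t<t'.$$

Assume now that the action is finite. If $\cT=[a,b]$, then $I_{[t,b]}\to I_{[a,b]}$ as $t\downarrow a$, because the sums in (\ref{eq:I}) are continuous in $t_0$. By superadditivity $I_{[a,t]}\to0$. So (\ref{eq:energy}) gives $\limsup_{t\downarrow a}\|w_t\|\le\|w_a\|$, and the weak convergence $w_t\to w_a$ is strong. If $\cT=(-\infty,b]$, then in the same way $I_{(-\infty,t]}\to0$ as $t\to-\infty$. Admissibility gives $\liminf_{a\to-\infty}\|w_a\|=0$, so $\|w_t\|^2\le\frac2\kappa I_{(-\infty,t]}\to0$.
\end{proof}

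The next lemma is the reason for the penalization by $\sinh^2h$ used in Section \ref{sec:paths}.

\begin{lem}
\label{lem:diss}
For every $\ve>0$ there are $M_\ve,c_\ve>0$, independent of $N$, with the following property. If $\rho,\rho'\in\cM$ and $h$ are step functions with $\rho-\rho'=\ve\sinh2h$ on $\RR$, then $|h|\le M_\ve$ and
$$\cH_N(\rho,h)\le\cH_N(\rho',h)-c_\ve\,\cE_N(h).$$
\end{lem}

\begin{proof}
The proof is in Appendix \ref{app:diss}.
\end{proof}

\section{Proofs}
\label{sec:proofs}

We first bound the correlations under exponential tilts of the relevant measures (Lemma \ref{lem:SR}). This leads to the lower bound of Proposition \ref{prop:lower}, which is the main step towards Theorems \ref{thm:dyn} and \ref{thm:static}. The current is treated last.

The starting point is the following identity, which is read off the generator. For a step function $h$ with exterior values $0,s$,
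\begin{equation}
\label{eq:gen}
e^{-n\langle\pi^N,h\rangle}\,n^{\gamma-1}L_{N,s}\,e^{n\langle\pi^N,h\rangle}=\iint K_N\,\pi^N(u)(1-\pi^N(v))(e^{\nabla h}-1)=\cH_N(\pi^N,h).
\end{equation}
For $s=0$ we have $L_{N,0}=L_N$.

\subsection{Correlation bounds}

A polynomial is \emph{stable} if it does not vanish when all its variables have positive imaginary part. A probability $\nu$ on $\{0,1\}^n$ is \emph{strongly Rayleigh} if $Z_\nu(z)=\nu(\prod_xz_x^{\eta_x})$ is stable. This property is preserved by exponential tilts and, by Hurwitz's theorem, by limits. We use three results from \cite[Section 4]{BBL}.
\begin{enumerate}
\item[(S1)] Under a strongly Rayleigh measure, distinct coordinates have nonpositive covariance.
\item[(S2)] A strongly Rayleigh measure on $\{0,1\}^n$ is a marginal of a strongly Rayleigh measure on $\{0,1\}^{2n}$ which is carried by configurations with exactly $n$ particles.
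\item[(S3)] Let $Z$ be a stable complex polynomial of degree at most one in each variable, and let $\tau$ exchange two variables. Then $\theta Z+(1-\theta)Z\circ\tau$ is stable for $\theta\in[0,1]$.
\end{enumerate}

Let $\mu_{N,s}$ be the left Perron eigenvector of $L_{N,s}$, normalized as a probability. It has full support, and $\mu_{N,0}=\mu_N$.

\begin{lem}
\label{lem:gen}
\begin{enumerate}[(a)]
\item The measures $\mu_{N,s}$ are strongly Rayleigh. So is the law at any time of the process started from a deterministic configuration.
\item There is a holomorphic function $F_N$ on $\CC\setminus(-\infty,-1]$, independent of $\alpha,\beta,s$, such that $n^{\gamma-1}\lambda_N(s)=F_N(\omega)$. On each compact set $|F_N|\le CF_N(1)$, with $C$ independent of $N$.
\end{enumerate}
\end{lem}

\begin{proof}
The proof is in Appendix \ref{app:gen}.
\end{proof}

For a probability $\nu$ on $\Omega_N$ and $h\in L^2$, let $P_\nu(h)=n^{-1}\log\nu(e^{n\langle\pi^N,h\rangle})$. Let $\nu^h$ be the probability proportional to $e^{n\langle\pi^N,h\rangle}\nu$. The gradient of $P_\nu$ at $h$ is the step function $\rho^h=\nu^h(\pi^N)\in\cM$.

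\begin{lem}
\label{lem:SR}
Let $\nu=\nu_N$ be strongly Rayleigh measures on $\Omega_N$.
\begin{enumerate}[(a)]
\item $Z_\nu(z)\ne0$ if $\mathrm{Re}\,z_x>0$ for all $x$.
\item Every subsequence has a further subsequence along which $P_\nu$ converges pointwise on $L^2$. The limit $P$ is convex and differentiable, and $P-\frac14\|\cdot\|^2$ is concave. Along this subsequence $\pi^N$ satisfies a large deviation principle with rate function $P^*$.
\item For every step function $h$ with exterior values $0,s$,
\begin{equation}
\label{eq:sign}
\nu^h\big(\cH_N(\pi^N,h)\big)\ge\cH_N(\rho^h,h).
\end{equation}
If $\Sigma$ is as in Lemma \ref{lem:H}, then uniformly in $h\in\Sigma$
\begin{equation}
\label{eq:closure}
\nu^{h^N}\big(\cH_N(\pi^N,h^N)\big)-\cH(\rho^{h^N},h)\to0.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
By (S2), $Z_\nu(z)=\tilde Z(z,1,\dots,1)$ with $\tilde Z$ stable and homogeneous. Multiplying all the variables by $i$ gives (a).

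Let $c_{xy}$ be the covariance of $\eta_x$ and $\eta_y$ under $\nu^h$. Apply (S2) to $\nu^h$. In the extended system the number of particles is fixed, so each row of the covariance matrix sums to zero. By (S1) we obtain
\begin{equation}
\label{eq:cov}
c_{xy}\le0\quad(x\ne y),\qquad \sum_{y\ne x}|c_{xy}|\le c_{xx}\le\tfrac14 .
\end{equation}
Hence the Hessian of $P_\nu$ on $L^2$ lies between $0$ and $\frac12$. Moreover $P_\nu$ is $1$-Lipschitz and vanishes at $0$. Subsequential limits $P$ therefore exist, they are convex, and $P-\frac14\|\cdot\|^2$ is concave. These two properties imply differentiability.

An exponentially tight sequence of laws on a locally convex space, whose limiting logarithmic Laplace transform $P$ is finite and G\^ateaux differentiable, satisfies a large deviation principle with rate function $P^*$ (\cite[Corollary 4.6.14]{DZ}). Since $\cM$ is weakly compact in $L^2$, this proves (b).

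Let $c(u,v)=c_{xy}$ when $u$ and $v$ lie in the cells of distinct sites $x,y\in\Lambda_N$, and let $c(u,v)=0$ otherwise. By (\ref{eq:cov}), the left side of (\ref{eq:sign}) minus the right side equals
$$\iint K_N\,\Phi(\nabla h)\,|c|\ \ge0 .$$
We also have $|c|\le1$ and $\iint|c|\le1/(4n)$. By Lemma \ref{lem:H}(a) the kernels $K_N\Phi(\nabla h^N)$, $h\in\Sigma$, are uniformly integrable. So for these functions the difference tends to $0$, and (\ref{eq:closure}) follows from the same lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dyn}}
\label{sec:paths}

We treat two settings together. In the \emph{deterministic setting}, $\cT=[0,T]$, the process starts as in Theorem \ref{thm:dyn}, and paths are required to start from $\rho_{\rm in}$. In the \emph{stationary setting}, $\cT=(-\infty,T]$ and the process is stationary.

\begin{prop}
\label{prop:lower}
In both settings, for every path $\br$ and every neighborhood $U$ of $\rho_T$,
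$$\liminf_{N\to\infty}\frac1n\log\PP(\pi_T^N\in U)\ge-I_\cT(\br).$$
\end{prop}

\begin{proof}
We may assume that the action is finite. Let $\nu_t$ be the law of the process at time $t$, which is strongly Rayleigh, and let $P_N(t,h)=P_{\nu_t}(h)$. It suffices to prove that for all $h\in L^\infty$
\begin{equation}
\label{eq:goal}
\liminf_{N\to\infty}P_N(T,h)\ge\langle\rho_T,h\rangle-I_\cT(\br).
\end{equation}
Indeed, every subsequential limit $P$ is continuous on $L^2$, so it then satisfies $P^*(\rho_T)\le I_\cT(\br)$. Lemma \ref{lem:SR}(b) gives the conclusion.

\emph{Step 1: a differential inequality.} Fix $\ve>0$, an interior point $a$ of $\cT$, and $\delta>0$ with $a-\delta\in\cT$. For $t\in[a,T]$ put $\rho_t^\delta=\delta^{-1}\int_{t-\delta}^t\rho_r\,dr$. By admissibility, $\cE(\rho^\delta_t)$ is bounded on $[a,T]$. Let $\Psi(h)=\int_0^1\sinh^2h\,du$ and
$$\sigma_N(t)=\max_h\big\{\langle\rho_t^\delta,h\rangle-P_N(t,h)-\ve\Psi(h)\big\},$$
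where $h$ runs over step functions vanishing outside $(0,1)$. The functional is strongly concave. Its maximizer $h_t$ solves
$$\Pi_N\rho_t^\delta-\nu_t^{h_t}(\pi^N)=\ve\sinh2h_t,$$
and is of class $C^1$ in $t$. By (\ref{eq:gen}), $\partial_tP_N(t,h)=\nu_t^h(\cH_N(\pi^N,h))$. Hence (\ref{eq:sign}) and Lemma \ref{lem:diss} give $|h_t|\le M_\ve$ and
\begin{equation}
\label{eq:ode}
\sigma_N'(t)\le\langle\partial_t\rho_t^\delta,h_t\rangle-\cH_N(\Pi_N\rho_t^\delta,h_t)-c_\ve\,\cE_N(h_t).
\end{equation}

\emph{Step 2: the limit $N\to\infty$.} Since $\cR_N\ge0$, Lemma \ref{lem:disc}(a) and Young's inequality bound the right side of (\ref{eq:ode}) by $C-\frac12c_\ve\cE_N(h_t)$, with $C$ independent of $t$ and $N$. Fix $t$. Along a subsequence on which $\sigma_N'(t)$ is bounded below, $\cE_N(h_t)$ is therefore bounded. By Lemma \ref{lem:disc}(b) we may assume that $h_t$ converges to some $g\in\HH$ with $|g|\le M_\ve$. We pass to the limit in $\cE_N(\Pi_N\rho^\delta_t,h_t)$ by Lemma \ref{lem:disc}(a),(b), and in $\cR_N$ by Fatou's lemma. This gives
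$$\limsup_{N\to\infty}\sigma_N'(t)\le\sup_{g\in\HH,\ |g|\le M_\ve}\big\{\langle\partial_t\rho_t^\delta,g\rangle-\cH(\rho_t^\delta,g)\big\}.$$
For such $g$, Lemma \ref{lem:I} gives
$$\langle\partial_t\rho_t^\delta,g\rangle=\frac1\delta\langle\rho_t-\rho_{t-\delta},g\rangle\le\frac1\delta I_{[t-\delta,t]}(\br)+\frac1\delta\int_{t-\delta}^t\cH(\rho_r,g)\,dr .$$
Put $e_r=\rho_r-\rho_t^\delta$. The Hamiltonian is quadratic in $\rho$, and $-e_r(u)e_r(v)\le\frac14(\nabla e_r)^2$. Therefore
\begin{equation*}
\begin{split}
\frac1\delta\int_{t-\delta}^t\cH(\rho_r,g)\,dr-\cH(\rho_t^\delta,g)&=-\frac1\delta\int_{t-\delta}^tdr\iint K\Phi(\nabla g)\,e_r(u)e_r(v)\\
&\le\frac{e^{2M_\ve}}\delta\int_{t-\delta}^t\cE(\rho_r-\rho_t^\delta)\,dr .
\end{split}
\end{equation*}
The last expression does not depend on $g$. Its integral over $t\in[a,T]$ tends to $0$ with $\delta$, by continuity of translations in $L^2(\cT;\HH)$. By superadditivity, $\delta^{-1}\int_a^TI_{[t-\delta,t]}\,dt\le I_\cT$. Since $\sigma_N'$ is bounded above, Fatou's lemma yields
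\begin{equation}
\label{eq:incr}
\limsup_{N\to\infty}\big(\sigma_N(T)-\sigma_N(a)\big)\le I_\cT(\br)+o_\delta(1).
\end{equation}

\emph{Step 3: the end points.} The mean $m_t^N=\EE[\pi_t^N]$ solves $\partial_tm^N_t=-A_N(m^N_t-\bar\rho^N)$. By Lemma \ref{lem:disc}(c), $m_a^N$ converges in $L^2$ to a profile $m_a$. It equals $\bar\rho+e^{-aA}(\rho_{\rm in}-\bar\rho)$ in the deterministic setting and $\bar\rho$ in the stationary one. In both cases Lemma \ref{lem:I} shows that $\|\rho_a-m_a\|\to0$ as $a\downarrow\inf\cT$.

We have $P_N(a,h)\ge\langle m_a^N,h\rangle$ by Jensen's inequality, and $\Psi(h)\ge\|h\|^2$. Hence $\sigma_N(a)\le\|\rho_a^\delta-m_a^N\|^2/(4\ve)$. For $h\in L^\infty$ we use $\Pi_Nh$ in the definition of $\sigma_N(T)$, and (\ref{eq:incr}) gives
$$\langle\rho_T^\delta,h\rangle-\ve\Psi(h)-\liminf_{N\to\infty}P_N(T,h)\le I_\cT(\br)+\frac{\|\rho_a^\delta-m_a\|^2}{4\ve}+o_\delta(1).$$
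Choose for $a$ a Lebesgue point of $t\mapsto\rho_t\in L^2$. Let $\delta\to0$, then $a\downarrow\inf\cT$, then $\ve\to0$. This proves (\ref{eq:goal}).
\end{proof}

We turn to the upper bound. For $\phi\in\cD$ and a fixed time $r$, (\ref{eq:gen}) and Lemma \ref{lem:H}(a) show that, on bounded intervals of times $t\ge r$,
$$\exp\Big\{n\langle\pi_t^N-\pi_r^N,\phi\rangle-n\int_r^t\cH(\pi_{t'}^N,\phi)\,dt'\Big\}$$
differs from a martingale of mean one by a uniform factor $e^{o(n)}$. Let $J$ be one of the sums in (\ref{eq:I}), with $\phi_i\in\cD$. Markov's inequality gives
\begin{equation}
\label{eq:J}
\PP\big(J(\pi^N_\cdot)>\ell\big)\le e^{-n\ell+o(n)}.
\end{equation}
Doob's inequality, applied with $\xi\phi$ for $\xi>0$, gives
$$\PP\Big(\sup_{r\le t\le r+\delta}\langle\pi_t^N-\pi_r^N,\phi\rangle>\ve\Big)\le\exp\Big\{-n\big(\xi\ve-\delta\max_\cM|\cH(\cdot,\xi\phi)|\big)+o(n)\Big\}.$$
Since $\cD$ is dense in $L^2$, it follows that for a metric $\mathrm{dist}$ on $\cM$, every $\ve>0$ and every compact interval $\cT'\subset\cT$,
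\begin{equation}
\label{eq:tight}
\lim_{\delta\to0}\limsup_{N\to\infty}\frac1n\log\PP\Big(\sup_{t,t'\in\cT',\,|t-t'|\le\delta}\mathrm{dist}(\pi_t^N,\pi_{t'}^N)>\ve\Big)=-\infty .
\end{equation}

\begin{prop}
\label{prop:upper}
In both settings, let $\mathcal F$ be a measurable set of paths which is closed under locally uniform convergence. Then
$$\limsup_{N\to\infty}\frac1n\log\PP(\pi^N_\cdot\in\mathcal F)\le-\inf_{\mathcal F}I_\cT.$$
\end{prop}

\begin{proof}
Call the left side $-\ell$ and assume $\ell<\infty$. The space of continuous paths is separable and metrizable. By Lemma \ref{lem:I} and the Lindel\"of property, $I_\cT=\sup_iJ_i$ on this space, for a sequence $J_i$ of sums as above.

For each $i$ use (\ref{eq:tight}) to choose $\delta_i$ such that the following event $E_i$ fails with probability at most $e^{-n(\ell+1)}$ for large $N$: we have $\mathrm{dist}(\pi^N_t,\pi^N_{t'})\le1/i$ whenever $t,t'\in\cT\cap[T-i,T]$ and $|t-t'|\le\delta_i$.

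Fix $j$. By (\ref{eq:J}) and a union bound, for some $N\ge j$ there is a trajectory in $\mathcal F$ which satisfies $E_i$ and $J_i\le\ell+1/j$ for all $i\le j$. By the Arzel\`a--Ascoli argument, a subsequence of these trajectories converges locally uniformly, as $j\to\infty$, to a continuous path $\br\in\mathcal F$. It satisfies $J_i(\br)\le\ell$ for all $i$, so $I_\cT(\br)\le\ell$.
\end{proof}

Proposition \ref{prop:upper} and Lemma \ref{lem:I} give the upper bound and the goodness in Theorem \ref{thm:dyn}. For the lower bound, fix $\ve>0$ and a path $\br$ of finite action which starts from $\rho_{\rm in}$. Choose $0=t_0<\dots<t_k=T$ so that $\br$ oscillates by at most $\ve$ on each $[t_{i-1},t_i]$. By (\ref{eq:tight}) we can arrange that $\pi^N_\cdot$ does the same, outside an event of probability at most $e^{-n(I_{[0,T]}(\br)+1)}$ for large $N$.

Let $0<\ve'<1/k$. For every neighborhood $U_i$ of $\rho_{t_i}$ there is a neighborhood $U_{i-1}$ of $\rho_{t_{i-1}}$ such that, for large $N$ and all $\eta$ with $\pi^N(\eta)\in U_{i-1}$,
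$$\PP_\eta\big(\pi^N_{t_i-t_{i-1}}\in U_i\big)\ge\exp\{-n(I_{[t_{i-1},t_i]}(\br)+\ve')\}.$$
Otherwise a diagonal sequence of initial configurations would contradict Proposition \ref{prop:lower}. Choose $U_k,U_{k-1},\dots,U_0$ in this order, all of diameter at most $\ve$. By the Markov property and superadditivity, for large $N$ the trajectory stays within distance $3\ve$ of $\br$ with probability at least $\frac12\exp\{-n(I_{[0,T]}(\br)+k\ve')\}$. Letting $\ve'\to0$ completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:static}}

By Lemma \ref{lem:I} the level sets of $V$ are compact. Propositions \ref{prop:lower} and \ref{prop:upper}, in the stationary setting with $T=0$, give the large deviation principle. By Varadhan's lemma, $P_N\to P=V^*$ on $L^2$. By Lemma \ref{lem:SR}(b) and the uniqueness of rate functions, $V=P^*$. The concavity of $P-\frac14\|\cdot\|^2$ is equivalent to the convexity of $P^*-\|\cdot\|^2$. The bound on the Hessian and the convergence $\mu_N(\pi^N)=\bar\rho^N\to\bar\rho$ give $P(h)\le\langle\bar\rho,h\rangle+\frac14\|h\|^2$. Hence $V(\rho)\ge\|\rho-\bar\rho\|^2$, and (i) is proved.

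By Lemma \ref{lem:SR}(a), $P_N$ extends holomorphically to the tube, which is convex. Let $h_1,h_2$ be real and bounded, with $\|h_2\|_\infty\le r<\pi/2$. On the disc $|z|<\pi/(2r)$ the function $z\mapsto P_N(h_1+zh_2)$ has real part at most $\|h_1\|_\infty+\pi/2$, and its modulus at $0$ is at most $\|h_1\|_\infty$. The Borel--Carath\'eodory inequality bounds it on smaller discs in terms of $r$ and $\|h_1\|_\infty$ only. It converges for real $z$, so by Vitali's theorem it converges at $z=i$. Thus $P_N$ is locally uniformly bounded and converges on the tube, which gives (ii).

In particular $z\mapsto P_N(z\phi)$ converges near $0$ with all its derivatives. The logarithmic Laplace transform of the variable in (iii) is
$$nP_N(z\phi/\sqrt n)-z\sqrt n\,\langle\bar\rho^N,\phi\rangle.$$
It tends to $\frac12z^2B(\phi,\phi)$, where $B$ is the Hessian of $P$ at $0$. The form $B$ is bounded on $L^2$, and it remains to compute it.

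Let $h\in\cD$ and $\nu=\mu_N$. By stationarity and (\ref{eq:gen}), the first term in (\ref{eq:closure}) vanishes. By convexity, $\rho^{h^N}$ converges weakly to the gradient $P'(h)$. We obtain the Hamilton--Jacobi equation
$$\cH(P'(h),h)=0,\qquad h\in\cD.$$
Take $h=z\phi$ with $\phi\in\cD$, divide by $z^2$ and let $z\to0$. This gives
$$2B(\phi,A\phi)=\iint K\bar\rho(u)(1-\bar\rho(v))(\nabla\phi)^2 .$$
Let $\chi=\bar\rho(1-\bar\rho)$. The symmetric part of $\bar\rho(u)(1-\bar\rho(v))(\nabla\phi)^2$ equals
$$\nabla(\chi\phi)\nabla\phi-\tfrac12\nabla\bar\rho\,\nabla\big((1-2\bar\rho)\phi^2\big)-(\nabla\bar\rho)^2\phi(u)\phi(v).$$
The middle term integrates to $0$ against $K$, because $(1-2\bar\rho)\phi^2\in\HH$. Let $\phi_t=e^{-tA}\phi$, which belongs to $\cD$. We conclude that
$$\frac d{dt}\big(B(\phi_t,\phi_t)-\langle\chi\phi_t,\phi_t\rangle\big)=\iint K(\nabla\bar\rho)^2\phi_t(u)\phi_t(v).$$
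Integrating over $t\ge0$ gives (\ref{eq:var}) for $\phi\in\cD$. For bounded $\phi$, apply this to $R_m\phi$ and let $m\to\infty$, using dominated convergence. \qed

\subsection{Proof of Theorem \ref{thm:current}}

Fix $s$, and put $\nu=\mu_{N,s}$ and $\hat\lambda_N=n^{\gamma-1}\lambda_N(s)$. By (\ref{eq:gen}), for every step function $h$ with exterior values $0,s$,
\begin{equation}
\label{eq:eig}
\hat\lambda_N=\nu^h\big(\cH_N(\pi^N,h)\big).
\end{equation}
Note that $\lambda(s)<\infty$, since $\cH(\cdot,s\psi)$ is bounded.

\emph{Step 1: the upper bound.} We use the fixed point argument behind Ky Fan's minimax inequality. Let $\ell>\lambda(s)$. For each $\rho\in\cM$ there is $h\in\cD_s$ with $\cH(\rho,h)<\ell$. This follows from Lemma \ref{lem:H}(b) if $\rho\in\cM_\cE$, and from Lemma \ref{lem:H}(c) otherwise. By compactness, finitely many open sets $\{\cH(\cdot,h_i)<\ell\}$, $1\le i\le k$, cover $\cM$. Let $(\zeta_i)$ be a continuous partition of unity subordinate to them.

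For a probability vector $t=(t_1,\dots,t_k)$ put $h(t)=\sum_it_ih_i$ and $\rho(t)=\rho^{h(t)^N}$. By Brouwer's theorem there is a vector $t$, depending on $N$, with $t_i=\zeta_i(\rho(t))$ for all $i$. For this vector, convexity gives
$$\cH(\rho(t),h(t))\le\sum_i\zeta_i(\rho(t))\,\cH(\rho(t),h_i)<\ell .$$
By (\ref{eq:eig}) and (\ref{eq:closure}), $\limsup_N\hat\lambda_N\le\ell$. Hence $\limsup_N\hat\lambda_N\le\lambda(s)$.

\emph{Step 2: a change of variables.} The following angles are suggested by the spin representation of the exclusion process (see \cite{TKL}). Write $\rho=\sin^2\theta$ with $0\le\theta\le\pi/2$, and put
$$X=\sin\theta(u)\cos\theta(v),\qquad Y=\cos\theta(u)\sin\theta(v).$$
Symmetrizing (\ref{eq:H}) gives the absolutely convergent formula
$$\cH(\rho,h)=\frac12\iint K\,q(\nabla h),\qquad q(t)=X^2(e^t-1)+Y^2(e^{-t}-1).$$
If $h=2g+\log\tan\theta$, then $\nabla h=2\nabla g+\log(Y/X)$, and
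\begin{equation}
\label{eq:q}
q\big(2\nabla g+\log(Y/X)\big)=\sin2\theta(u)\sin2\theta(v)\sinh^2(\nabla g)-\sin^2(\nabla\theta).
\end{equation}
If exactly one of $X,Y$ vanishes, (\ref{eq:q}) holds with $q(\pm\infty)$ understood as a limit. If both vanish, then $q\equiv0$ and the right side is $0$.

Let $\cG(\theta,g)$ be the integral of the right side of (\ref{eq:q}) against $\frac12K$, and let $\cG_N(\theta,g)$ be its integral against $\frac12K_N$. Let $\theta_-,\theta_+$ be the angles of $\alpha,\beta$, and put
$$g_-=-\tfrac12\log\tan\theta_-,\qquad g_+=\tfrac12(s-\log\tan\theta_+),\qquad r_0=\max_\pm|\theta_\pm-\tfrac\pi4|.$$
Let $\Theta=\{\theta\in\HH_{\theta_-,\theta_+}\,;\,|\theta-\frac\pi4|\le r_0\}$. We claim that
\begin{equation}
\label{eq:G}
\lambda(s)\le\tilde\lambda:=\sup_{\theta\in\Theta}\ \inf_{g\in\HH^\infty_{g_-,g_+}}\cG(\theta,g).
\end{equation}

Let $\rho=\sin^2\theta\in\cM_\cE$ and $g\in\HH^\infty_{g_-,g_+}$. For $r_0\le r<\pi/4$ let $\theta^r$ be $\theta$ truncated to $[\frac\pi4-r,\frac\pi4+r]$. It is a Lipschitz function of $\rho$, so $h_r=2g+\log\tan\theta^r$ belongs to $\HH^\infty_{0,s}$. Unless $X=Y=0$, the number $\nabla\log\tan\theta^r$ lies between $0$ and $\log(Y/X)$, and tends to the latter as $r\uparrow\pi/4$. By convexity of $q$,
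$$q(\nabla h_r)\le\max\{q(2\nabla g),\,\sinh^2(\nabla g)\},$$
and the right side is integrable against $K$. Fatou's lemma gives
$$\inf_h\cH(\rho,h)\le\limsup_{r\uparrow\pi/4}\cH(\rho,h_r)\le\cG(\theta,g).$$
Truncation increases $\sin2\theta$ and decreases $|\nabla\theta|\le\pi/2$. So $\cG(\theta,g)\le\cG(\theta^{r_0},g)$. Since $\theta^{r_0}\in\Theta$, this proves (\ref{eq:G}).

\emph{Step 3: the lower bound.} Let $\theta\in\Theta$ and $\theta_N=\Pi_N\theta$. Since $\nu$ has full support, the map $h\mapsto\rho^h$ is onto $(0,1)^{\Lambda_N}$. So there is a step function $h$ with exterior values $0,s$ and $\rho^h=\sin^2\theta_N$. Write $h=2g_N+\log\tan\theta_N$. By (\ref{eq:eig}) and (\ref{eq:sign}),
$$\hat\lambda_N\ge\cG_N(\theta_N,g_N).$$
This remains true after truncating $g_N$ to the interval with end points $g_-$ and $g_+$.

By Lemma \ref{lem:disc}(a), $\iint K_N\sin^2(\nabla\theta_N)\to\iint K\sin^2(\nabla\theta)$. Moreover $\sin2\theta_N\ge\cos2r_0>0$, and $\hat\lambda_N$ is bounded above by Step 1. Hence $\cE_N(g_N)$ is bounded. Lemma \ref{lem:disc}(b) and Fatou's lemma give $\liminf_N\hat\lambda_N\ge\inf_g\cG(\theta,g)$. Together with Steps 1 and 2, this shows that $\hat\lambda_N\to\lambda(s)=\tilde\lambda$, and (i) is proved.

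\emph{Step 4: the function $F$.} By Lemma \ref{lem:gen}(b), $\hat\lambda_N=F_N(\omega)$. For each $\omega$ we may therefore choose convenient parameters.

For $\omega=\sinh^2a$, take $\alpha=\beta=\frac12$ and $s=2a$. Then $\Theta=\{\frac\pi4\}$, $g_-=0$ and $g_+=a$, so $\tilde\lambda$ is the right side of (\ref{eq:F+}).

For $\omega=-\sin^2a$, take $\theta_\pm=\frac\pi4\pm\frac a2$ and $s=\log\tan\theta_+-\log\tan\theta_-$. Then $g_-=g_+$, so the infimum in (\ref{eq:G}) is attained at a constant function. After a shift of $\theta$ by $\theta_-$, we see that $\tilde\lambda$ is the right side of (\ref{eq:F-}).

Thus $F_N\to F$ on $(-1,\infty)$. By Lemma \ref{lem:gen}(b) and Vitali's theorem, the convergence extends to a locally uniform convergence on $\CC\setminus(-\infty,-1]$. This proves (ii) and the convergence of all derivatives of $\hat\lambda_N$.

Using $\sinh^2t\ge t^2$ and the competitor $g=a\psi$ in (\ref{eq:F+}), we get
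$$\cC a^2\le F(\sinh^2a)\le\cC\sinh^2a .$$
Hence $F'(0)=\cC$ and $\lambda'(0)=(\alpha-\beta)\,\cC$. The lower bound also shows that $\lambda(s)/|s|\to\infty$ as $|s|\to\infty$. The convex functions $N^{\gamma-1}\lambda_N$ converge locally uniformly to this superlinear limit, so their Legendre transforms converge. This completes the proof of (iii). \qed

\appendix

\section{The tilted generator and proof of Lemma \ref{lem:gen}}
\label{app:gen}

We view functions on $\Omega_N$ as elements of $(\RR^2)^{\otimes n}$. Let $\tau_{xy}$ exchange the factors $x$ and $y$, and let $B^{(x)}$ be the matrix $B$ acting on the factor $x$. Then
\begin{equation}
\label{eq:tilt}
L_{N,s}=\sum_{1\le x<y\le n}p(y-x)(\tau_{xy}-1)+\sum_{x=1}^n\big\{r_x^-(B_-^{(x)}-1)+r_x^+(B_+^{(x)}-1)\big\},
\end{equation}
where
$$B_-=\begin{pmatrix}1-\alpha&\alpha\\1-\alpha&\alpha\end{pmatrix},\qquad B_+=\begin{pmatrix}1-\beta&\beta e^{-s}\\(1-\beta)e^s&\beta\end{pmatrix}.$$
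Both matrices are projections of rank one.

(a) By the Trotter formula, $e^{tL_{N,s}}$ is a limit of products of two kinds of factors. The first kind is $\theta+(1-\theta)\tau_{xy}$, which preserves the stability of generating polynomials by (S3). The second kind is $M^{(x)}$ with $M=\theta+(1-\theta)B_\pm$ and $0<\theta\le1$. The matrix $M$ has nonnegative entries and determinant $\theta>0$. It transforms a generating polynomial $Z$, seen as a function of $z_x$, into
$$(M_{00}+M_{01}z_x)\,Z\Big(\frac{M_{10}+M_{11}z_x}{M_{00}+M_{01}z_x}\Big).$$
This M\"obius map preserves the upper half-plane, so stability is again preserved. A point mass $\delta_\eta$ is strongly Rayleigh. Hence so is the normalization of $\delta_\eta e^{tL_{N,s}}$, and so is its limit $\mu_{N,s}$ as $t\to\infty$.

(b) The dependence on $\omega$ alone is the symmetry found in \cite{DDR} (see also \cite{ABDS}). We allow $\alpha,\beta\in[0,1]$ here. For $s\ne0$ the vectors
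$$v_-=(1,1)^T,\qquad v_+=(1,e^s)^T/(1-\alpha+\alpha e^s)$$
form a basis. Since $1+\omega=(1-\alpha+\alpha e^s)(1-\beta+\beta e^{-s})$, we have
$$B_-v_-=B_-v_+=v_-,\qquad B_+v_+=v_+,\qquad B_+v_-=(1+\omega)v_+ .$$
The operators $\tau_{xy}$ are unchanged when this basis is used in every factor. So the spectrum of (\ref{eq:tilt}) depends only on $\omega$, and by continuity this includes $s=0$. This defines $F_N$ on $(-1,\infty)$.

To extend $F_N$, take $\alpha=1$, $\beta=0$ and $z=e^s=1+\omega$. The factor $\theta+(1-\theta)B_+^{(x)}$ now acts by the substitution $z_x\mapsto\theta z_x+(1-\theta)z$, and the other factors do not involve $z$. Starting from a point mass, all Trotter products are therefore stable jointly in $(z_1,\dots,z_n,z)$.

Set $z_x=1$ for all $x$. We obtain polynomials in $z$ with nonnegative coefficients and value $1$ at $z=1$, which converge to $\EE[z^{Q_t}]$. By Hurwitz's theorem their zeros are real. So each of them has the form $\prod_i(1+T_i\omega)$ with $0<T_i\le1$. On a compact subset of $\CC\setminus(-\infty,-1]$,
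$$|\log(1+T\omega)|\le C\log(1+T)\qquad\text{for all }T\in[0,1].$$
The holomorphic function $\sum_i\log(1+T_i\omega)$ is thus bounded there by $C$ times its value at $\omega=1$. We apply Vitali's theorem twice: first in the Trotter limit, and then, after division by $t$, as $t\to\infty$. This gives the extension of $F_N$ and the bound. \qed

\section{Proof of Lemma \ref{lem:disc}}
\label{app:disc}

(a) The kernel $K_N$ is constant on products of cells. By Jensen's inequality,
$$|d_N\Pi_Nf|^2\le8\,(\Pi_N\otimes\Pi_N)|df|^2 .$$
The right side converges in $L^1(D)$, and $d_N\Pi_Nf\to df$ almost everywhere. The generalized dominated convergence theorem gives the result.

(b) The sequence is bounded in $L^2$, since $\cE_N(f_N)\ge c_0\|f_N-a\|^2$. Let $\delta\ge1/n$. If $|u-v|\le\delta$, then either $u$ and $v$ lie in the same cell, or $K_N(u,v)\ge c_\gamma(2\delta)^{-1-\gamma}$. The moving average $f_N^\delta(u)=\frac1{2\delta}\int_{u-\delta}^{u+\delta}f_N(v)\,dv$ therefore satisfies
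$$\|f_N-f_N^\delta\|^2\le C\delta^\gamma\,\cE_N(f_N).$$
For fixed $\delta$ the functions $f_N^\delta$ are bounded and equicontinuous on $[0,1]$. So $(f_N)$ is relatively compact in $L^2$, and a subsequence converges in $L^2$ and a.e.\ to some $f$. Then $d_Nf_N$ converges a.e.\ to $df$ and is bounded in $L^2(D)$. Hence $df\in L^2(D)$ and the convergence holds weakly.

(c) By (a), $\limsup_N\cE_N(\psi^N)\le\lim_N\cE_N(\Pi_N\psi)=\cC$. By (b), every limit point of $\psi^N$ lies in $\HH_{0,1}$ and has energy at most $\cC$, so it equals $\psi$. Thus $d_N\psi^N\to d\psi$ weakly and the norms converge, so the convergence is strong.

Let $\phi_N=A_N^{-1}\Pi_Nf_N$. Then $\cE_N(\phi_N,g)=\langle f_N,g\rangle$ for all step functions $g$ vanishing outside $(0,1)$. Taking $g=\phi_N$ shows that $\cE_N(\phi_N)$ is bounded. By (a) and (b), every limit point $\phi$ satisfies $\cE(\phi,g)=\langle f,g\rangle$ for all $g\in\HH$, so $\phi=A^{-1}f$. Moreover $\cE_N(\phi_N)=\langle f_N,\phi_N\rangle\to\cE(\phi)$, which gives the strong convergence of $d_N\phi_N$.

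By iteration, $A_N^{-k}\Pi_Nf_N\to A^{-k}f$ in $L^2$ for every $k\ge1$. On $[0,1/c_0]$ the function $x\mapsto e^{-t/x}$ is a uniform limit of polynomials without constant term. The convergence of the semigroups follows. \qed

\section{Proof of Lemma \ref{lem:diss}}
\label{app:diss}

Since $|\rho-\rho'|\le1$, we can take $M_\ve=\frac12\operatorname{arcsinh}(1/\ve)$. Put $m=(\rho+\rho')/2$ and $w=\ve\sinh2h$. Then
$$\cH_N(\rho,h)-\cH_N(\rho',h)=\iint K_N\big[w(u)(1-m(v))-m(u)w(v)\big](e^{\nabla h}-1).$$
Consider a pair with $a=h(u)<b=h(v)$, and let $t=b-a$. Apart from the factor $K_N$, the contributions of $(u,v)$ and $(v,u)$ add up to
$$-\ve\,(1-e^{-t})\,S,\qquad S=\zeta\sinh2b-\xi\sinh2a,$$
where $\xi=(1-m(v))e^t+m(v)$ and $\zeta=m(u)e^t+1-m(u)$. Both numbers lie in $[1,e^t]$. We check that $S\ge t/2$.

If $a\le0\le b$, then $S\ge\sinh2b-\sinh2a\ge2t$. If $a\ge0$, then
$$S\ge\sinh2b-e^t\sinh2a=e^b\big(e^{-b}\sinh2b-e^{-a}\sinh2a\big)\ge t/2,$$
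because $e^{-x}\sinh2x$ has derivative $(e^x+3e^{-3x})/2\ge1/2$ for $x\ge0$. The case $b\le0$ follows by replacing $(a,b,\xi,\zeta)$ with $(-b,-a,\zeta,\xi)$.

Finally $t\le2M_\ve$, so $1-e^{-t}\ge e^{-2M_\ve}t$. The lemma holds with $c_\ve=\frac\ve2e^{-2M_\ve}$. \qed

\end{document}
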